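\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[paper=a4paper]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{question}[prop]{Question}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\begin{document}

\title[Hyperbolic maps with many sinks]{Hyperbolic quadratic H\'enon maps with arbitrarily many sinks and prescribed quasi-solenoids}
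\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any finite collection of hyperbolic quadratic polynomials with connected Julia sets occurs, by renormalization, inside a single hyperbolic quadratic H\'enon map, which has no further attracting cycles. Its Julia set can be made connected, or else disconnected with the given polynomials providing the complete list of its quasi-solenoids. Thus neither the number of attracting cycles nor the number of quasi-solenoids of a hyperbolic automorphism of $\C^2$ is bounded in terms of the degree. The connected examples accumulate on the whole boundary of the Mandelbrot set, and any given number of attracting cycles occurs for every sufficiently small Jacobian.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preamble on attracting cycles}
A hyperbolic polynomial automorphism of $\C^2$ has finitely many attracting cycles \cite{bs1}, but the general theory does not say how many. Without hyperbolicity there is no bound. The Newhouse phenomenon \cite{newhouse} was brought to this setting by Buzzard \cite{buzzard}, and infinitely many sinks are now known to occur in the quadratic family as well (see \cite{bmp, degenerate}). These sinks come from homoclinic tangencies, with no control on the rest of the dynamics. Since hyperbolicity is not dense, one cannot simply perturb such maps into hyperbolic ones.

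In fact few hyperbolic maps are known. Besides horseshoes, there are the small perturbations of hyperbolic polynomials, studied by Hubbard and Oberste-Vorth \cite{HOV2} and by Forn{\ae}ss and Sibony \cite{fs}, and several examples of a different nature, certified by Ishii \cite{ishii} with computer assistance. Hubbard proposed a quadratic map with two attracting cycles, which was explored by Oliva \cite{oliva}. Its hyperbolicity is reported in \cite{DL} as unconfirmed.

In this paper we show, without any computer assistance, that hyperbolic dynamics has unbounded complexity already in degree two.

\subsection{One-dimensional prototype}
Every attracting cycle of a polynomial attracts a critical point. For hyperbolic polynomials this has the following classical consequence.

\begin{thm}\label{thm:folklore}
A hyperbolic polynomial of degree $d$ has at most $d-1$ attracting cycles, and its Julia set has at most $d-1$ cycles of non-trivial components.
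\end{thm}

The qualitative part of this statement was extended to dimension two by Dujardin and Lyubich \cite{DL}. Let $f$ be hyperbolic of degree $d$, with $\abs{\operatorname{Jac} f}<1/d$ and a disconnected Julia set $J$. They proved that $J$ has finitely many non-trivial periodic components, and that these attract all the other non-trivial ones. Each of them is a \emph{quasi-solenoid}: it has local product structure, its stable slices are totally disconnected, and its unstable slices are locally connected and unbounded in the leaves. The basic example is the natural extension of a hyperbolic polynomial on its connected Julia set.

This refined spectral decomposition raises a realization problem: how many quasi-solenoids can there be, and which ones can coexist?

\subsection{Main result}
We work with the quadratic H\'enon family
$$f_{b,c}(z,w)=(z^2+c-bw,\,z),\qquad b\neq 0,$$
where $b$ is the Jacobian, and we denote the Mandelbrot set by $\cM$. If $p$ is a polynomial, a \emph{copy of $p$} in $J$ is a compact set $\Lambda\subset J$, invariant under some iterate $f^T$, such that $f^T|_\Lambda$ is topologically conjugate to the natural extension of $p$ on its Julia set.

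\begin{mainthm}
Let $p_1,\ldots,p_N$ be hyperbolic quadratic polynomials with connected Julia sets, not necessarily distinct. There exists a hyperbolic quadratic H\'enon map $f$ with exactly $N$ attracting cycles, whose Julia set $J$ contains copies $\Lambda_1,\ldots,\Lambda_N$ of $p_1,\ldots,p_N$ with pairwise disjoint orbits. Moreover $f$ can be chosen of either of the following types:
\begin{enumerate}
\item $J$ is connected;
\item $J$ is disconnected, and its quasi-solenoidal components are exactly the iterates of $\Lambda_1,\ldots,\Lambda_N$.
\end{enumerate}
The parameters $(b,c)$ of type (1) accumulate on every point of $\set{0}\times\partial\cM$, and those of type (2) accumulate on $(0,-2)$.
\end{mainthm}

So neither bound in Theorem~\ref{thm:folklore} has an analogue in $\C^2$, and the finiteness theorem of \cite{DL} cannot be made uniform in the degree. For $N\geq2$ these maps are not conjugate to small perturbations of hyperbolic quadratic polynomials. Hubbard's phenomenon of coexisting sinks is also not tied to special values of the Jacobian:

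\begin{thm}\label{thm:all_b}
For every $N\geq 2$ there exists $b_N>0$ with the following property. For every $b\in\C$ with $0<\abs{b}<b_N$ there is a non-empty open set of parameters $c$ such that $f_{b,c}$ is hyperbolic, has a connected Julia set, and has exactly $N$ attracting cycles.
\end{thm}

\subsection{Outline}
There are only two parameters, and we have to control all the folds of the unstable manifolds at once. Let $c_0$ be a Misiurewicz parameter and let $(b,c)$ be close to $(0,c_0)$. The critical value of $z^2+c$ then splits into a cloud of values $v_\omega$, indexed by the backward orbits $\omega$ of the critical point. Fix one of them, $v_*$. The others fall into clusters, the $j$-th cluster lying at distance about $\abs{b}^j$ from $v_*$. In Section~\ref{sec:critical} we show that \emph{$f$ is hyperbolic as soon as each cluster escapes or is attracted by a sink}.

We build the $i$-th sink out of the cluster of index $e_i=2^i-1$. It comes from a quadratic-like return map $R_i$ on a window of size $\abs{b}^{e_i}$. This window contains $v_*$ and all the deeper clusters. We arrange that $v_*$ lies almost on the Julia set of $R_i$, so that the deeper clusters remain sensitive to the parameter and can be used for the next sink (Section~\ref{sec:folds}).

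The main problem is the fate of the exponentially many clusters in between, for which no parameter is left. The map $R_i$ remains almost quadratic up to the scale $\abs{b}^{e_i/2}$, so it sends a point at distance $\abs{b}^j$ from $v_*$, where $e_{i-1}<j<e_i$, to a point at distance $\abs{b}^{2j-e_i}$. The key observation is that \emph{with our choice of the $e_i$, this process always stops at one of the exponents $e_k$}, that is, inside a window. The landing positions are monomials in finitely many moduli. This reduces the problem to a finite question on quadratic Julia sets, which is solved in Section~\ref{sec:config} by using their spiraling.

We assemble the connected examples in Section~\ref{sec:connected}. In Section~\ref{sec:disconnected} we omit the first window and let the corresponding clusters escape, which cuts the small Julia sets apart.

\subsection*{Notes}
The view of the critical point of a strongly dissipative map as a Cantor-like set, and the recovery of horizontal cones after a fold, go back to Benedicks and Carleson \cite{bc}. Quadratic-like return maps near Misiurewicz parameters and tangencies are classical \cite{dh, mcmullen, pt}. The scheme of creating one sink while keeping another fold available appears in the work of Benedicks, Martens and Palmisano \cite{bmp}. What is added here is the control of all the remaining folds. The final argument of Section~\ref{sec:disconnected} is a variation on the proof of \cite[Thm 8.4]{DL}.

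\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Vocabulary and known results}\label{subs:vocabulary}
We write $f=f_{b,c}$ and $f^n(x)=(x_n,x_{n-1})$, so that
$$x_{n+1}=x_n^2+c-bx_{n-1}.$$
As usual $K^\pm$ is the set of points with bounded forward (resp. backward) orbit, $J^\pm=\partial K^\pm$, $K=K^+\cap K^-$, $J=J^+\cap J^-$, and $G^+=\lim 2^{-n}\log^+\abs{x_n}$. A point \emph{escapes} if it is not in $K^+$. The map $f$ is \emph{hyperbolic} if $J$ is a hyperbolic set. In this case the interior of $K^+$ is a finite union of attracting basins and $J^+$ is laminated by stable manifolds \cite{bs1}. Hyperbolicity is an open condition, and the topology of $J$ and the number of attracting cycles are locally constant among hyperbolic maps.

Let $\dd_r=\set{\abs z<r}$ and $\bb=\dd_3^2$. For the parameters that we consider, $K\subset\bb$, and an orbit which leaves $\bb$ escapes, with $\abs{x_{n+1}}\geq 2\abs{x_n}$ from then on. We will use the following results.

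\begin{thm}[Lyubich--Peters \cite{lp}]\label{thm:lp}
If $\abs b<1/4$, and $f$ has a dominated splitting on $J$ and no semi-parabolic cycle, then $f$ is hyperbolic.
\end{thm}

\begin{thm}[Dujardin--Lyubich {\cite[Thm B and Appendix A]{tangencies}}]\label{thm:crit}
Let $\abs b<1/16$. Let $\mathcal B$ be the basin of a semi-parabolic cycle, or of an attracting cycle whose multipliers have distinct moduli. Then the unstable manifold of any saddle has a tangency with the strong stable foliation of $\mathcal B$.
\end{thm}

\begin{thm}[Bedford--Smillie \cite{bs6}, see also {\cite[\S 2.1]{DL}}]\label{thm:bs}
If $\abs b<1$ and $J$ is disconnected, then the unstable manifold of any saddle contains a closed Jordan domain $\Delta$ such that $\partial\Delta\cap K^+=\emptyset$ and $\Delta\cap K^+$ has infinitely many components.
\end{thm}

We set $Q_\gamma(z)=z^2+\gamma$. Its Julia set is denoted by $J_\gamma$ and the interior of its filled Julia set by $U_\gamma$. We let $\beta(\gamma)$ be its $\beta$-fixed point and $\lambda(\gamma)=2\beta(\gamma)$ be the corresponding multiplier.

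\subsection{The degenerate limit}\label{subs:limit}
Fix $c_0$ such that $Q_{c_0}^{k_0}(0)=\beta_0:=\beta(c_0)$ for some $k_0\geq 2$. Such parameters are dense in $\partial\cM$. The orbit of $0$ never returns to $0$, and $c\mapsto Q_c^{k}(0)-\beta(c)$ has a simple zero at $c_0$ for $k\geq k_0$ (see \cite{dh}). Fix also an integer $\nu\geq1$, and put
$$L=2^\nu,\qquad M=8L,\qquad M'=M+k_0,\qquad \delta=\abs b^{M-1/2}.$$
\emph{Throughout the paper $b$ tends to $0$ and $\abs{c-c_0}\leq\abs b^{1/3}$. All statements are meant for small $b$, and all estimates are uniform in $c$.}

Let $q=(x_q,x_q)$ be the saddle fixed point near $(\beta_0,\beta_0)$, and $\mu$ be its unstable multiplier. With $\mu_0=2\beta_0$, we have $\mu^s=\mu_0^s(1+o(1))$ whenever $s=O(\abs{\log\abs b})$. We parameterize $W^u(q)$ by $\psi(t)=(X(t),X(t/\mu))$, where $X$ is the entire function such that
$$X(\mu t)+bX(t/\mu)=X(t)^2+c,\qquad X(0)=x_q,\qquad X'(0)=-1 .$$
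Solving this equation in power series shows that $X$ is holomorphic in $(b,c)$ near $(0,c_0)$. Its limit $X_0$ is the Poincar\'e function of $Q_{c_0}$ at $\beta_0$, which is onto $\C$. For $c_0=-2$ we have $\mu_0=4$ and $X_0(t)=2\cos\sqrt t$.

\subsection{Coordinates near the saddle}
The next lemma measures the influence of the past on the present.

\begin{lem}\label{lem:memory}
Fix $k$. Let $(x_j)$ and $(x'_j)$ be two orbits with $x_0=x'_0$, such that $x_{-j}+x'_{-j}$ is bounded away from $0$ for $1\leq j<k$. Then for these $j$,
$$x_{-j}-x'_{-j}=\frac{b+O(b^2)}{x_{-j}+x'_{-j}}\,(x_{-j-1}-x'_{-j-1}).$$
\end{lem}

\begin{proof}
The differences $\Delta_j=x_{-j}-x'_{-j}$ satisfy $\Delta_{j-1}=(x_{-j}+x'_{-j})\Delta_j-b\Delta_{j+1}$ and $\Delta_0=0$. By induction $\Delta_{j-1}=O(b)\Delta_j$, and the formula follows.
\end{proof}

Fix a small disk $V$ about $\beta_0$ such that $Q_{c_0}^{-1}(V)=V'\cup(-V')$ with $V'\Subset V$. Fix $t_0>0$ such that $X_0$ maps $\dd_{2t_0}$ univalently into $V$. We use coordinates $(t,\sigma)$ defined by
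$$(z,w)=\psi(t)+(0,\sigma),\qquad \abs t\leq t_0,$$
and we let $\cN=\set{\abs t<t_0,\ \abs\sigma<\delta}$.

\begin{lem}\label{lem:gap}
Let $x=(t,\sigma)$ be such that $\abs{x_{-j}}\leq3$ for $1\leq j\leq M+1$. If $x_{-1},\ldots,x_{-M}$ belong to $V$, then $\sigma=O(\abs b^M)$. Otherwise $\abs\sigma\gtrsim\abs b^{M-1}$. In particular $\abs\sigma\neq\delta$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:memory} to the orbits of $x$ and $\psi(t)$. In the second case, the first $x_{-j}$ which is not in $V$ is close to $-V'$, hence $\abs\sigma\asymp\abs b^{j-1}$.
\end{proof}

\begin{defi}
A holomorphic function $R$ on a subdomain of $\dd_{t_0}$ is \emph{realized by $f^T$ with error $\delta'$} if for every $x\in\cN$ such that $t(x)$ lies in this domain, we have $f^T(x)\in\cN$,
$$\abs{t(f^T(x))-R(t(x))}\leq\delta'\quad\text{and}\quad\abs{\sigma(f^T(x))}\leq\abs b^{1/4}\delta .$$
\end{defi}

For instance the \emph{linear map} $t\mapsto\mu t$ on $\set{\abs{\mu t}<t_0/2}$ is realized by $f$ with error $O(\delta)$.

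\section{The critical set}\label{sec:critical}

\subsection{Critical values}\label{subs:values}
A \emph{past} is a sequence $\omega=(\omega_1,\ldots,\omega_M)$ such that $Q_{c_0}(\omega_1)=0$ and $Q_{c_0}(\omega_{j+1})=\omega_j$. No $\omega_j$ vanishes. For each past choose a zero $t_\omega$ of $X_0$ such that $X_0(t_\omega/\mu_0^j)=\omega_j$ for $j\leq M$. Since $0$ is not periodic, $X_0'$ does not vanish at the points $t_\omega/\mu_0^j$, $j\geq0$. So $\psi$ maps a neighborhood of $t_\omega$ onto a graph $w=h_\omega(z)$ over a fixed small disk about $0$. On this disk define
$$G_\omega(z)=t\big(f^{M'}(z,h_\omega(z))\big).$$
For $b=0$ this is $X^{-1}\circ Q_c^{M'}$. Hence $G_\omega$ has a unique critical point $z_\omega=O(b)$, which is uniformly non-degenerate. The critical value $v_\omega=G_\omega(z_\omega)$ is holomorphic in $(b,c)$, and
\begin{equation}\label{eq:transverse}
v_\omega=0\quad\text{and}\quad\partial_cv_\omega\neq0\qquad\text{at }(0,c_0).
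\end{equation}

Fix a reference past $\omega^*$, with critical value $v_*$. The \emph{depth} of a past $\omega\neq\omega^*$ is the least $j$ such that $\omega_j\neq\omega_j^*$; then $\omega_j=-\omega^*_j$.

\begin{lem}\label{lem:values}
There is a constant $A\neq0$ such that if $\omega$ has depth $j$, then
$$v_\omega=v_*+(w_j+o(1))\,b^j,\qquad\text{where }\ w_j=\frac{2A\,\omega^*_j}{\prod_{k<j}2\omega_k^*}.$$
If $c_0=-2$ then $A>0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:memory}, $(h_\omega-h_{\omega^*})/b^{j-1}$ converges uniformly to a function whose value at $0$ is $-2\omega_j^*/\prod_{k<j}2\omega^*_k$. Now $G_\omega(z)=\Phi(z^2+c-bh_\omega(z),z)$, where $\Phi=t\circ f^{M'-1}$ converges to $(z,w)\mapsto X_0^{-1}(Q_{c_0}^{M'-1}(z))$. Let $A$ be the $z$-derivative of this limit at $c_0$; it equals $4^{M'-1}$ for $c_0=-2$. Then $(G_\omega-G_{\omega^*})/b^j$ converges uniformly to a function whose value at $0$ is $w_j$. It follows that $z_\omega-z_{\omega^*}=O(b^j)$, and the critical values differ by $(w_j+o(1))b^j$.
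\end{proof}

A time $n$ is \emph{deep} for an orbit if $\abs{x_n}<\abs b^{1/4}$. Assume that $0$ is deep and that $\abs{x_{-j}}\leq 3$ for $1\leq j\leq M+1$. Then $(x_{-1},\ldots,x_{-M})=\omega+o(1)$ for a unique past $\omega$. If $(x'_j)$ is the orbit of $(x_0,h_\omega(x_0))$, Lemma~\ref{lem:memory} gives
\begin{equation}\label{eq:shadow}
x_{-j}-x'_{-j}=O(\abs b^{M+1-j}),\qquad 1\leq j\leq M .
\end{equation}
Let $\cC_\omega$ be the set of such points $x$ for which $\abs{x_0-z_\omega}\leq\abs b^L$. The \emph{critical set} is $\cC=\bigcup_\omega\cC_\omega$. By \eqref{eq:shadow} and Lemma~\ref{lem:gap},
\begin{equation}\label{eq:image}
f^{M'}(\cC_\omega)\subset\cN\quad\text{and}\quad t=v_\omega+O(\abs b^{2L})\ \text{ on }f^{M'}(\cC_\omega).
\end{equation}

\subsection{A criterion for hyperbolicity}
The set $\cC$ plays the role of the critical point of a polynomial.

\begin{thm}\label{thm:criterion}
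Assume that every point of $\cC$ either escapes or converges to one of $N$ given attracting cycles. Then $f$ is hyperbolic and has no other attracting cycle. If no point of $\cC$ escapes, then $J$ is connected.
\end{thm}

Along an orbit, tangent vectors $(u_n,u_{n-1})$ satisfy $u_{n+1}=2x_nu_n-bu_{n-1}$. We call a non-zero vector \emph{horizontal} if $\abs{u_n}\geq\abs b^{1/2}\abs{u_{n-1}}$.

\begin{lem}\label{lem:cone}
Let $x\in\bb$ have a forward orbit disjoint from $\cC$, with no deep time in $[0,M)$. Let $(u_0,u_{-1})$ be horizontal. If $n\geq 0$ is not one of the $M'-1$ times following a deep time, then $(u_n,u_{n-1})$ is horizontal and $\abs{u_n}\geq\abs b^{n/4}\abs{u_0}$.
\end{lem}

\begin{proof}
If the vector is horizontal at a time $n$ which is not deep, then
$$\abs{u_{n+1}}\geq(2\abs b^{1/4}-\abs b^{1/2})\abs{u_n}\geq\abs b^{1/4}\abs{u_n},$$
so it is horizontal at time $n+1$. After a deep time the orbit follows that of $0$ under $Q_{c_0}$, so deep times are more than $M+M'$ apart. It remains to cross a deep time. Shift it to $0$. By induction the vector is horizontal at time $-M$, and we have to show that it is horizontal at time $M'$, with $\abs{u_{M'}}\geq\abs b^{M'/4}\abs{u_0}$.

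The slopes $r_j=u_{j-1}/u_j$ satisfy $r_{j+1}=1/(2x_j-br_j)$. The slopes $r'_j$ of $W^u(q)$ along the orbit $(x'_j)$ of \eqref{eq:shadow} satisfy the corresponding relation, and are bounded for $-M\leq j\leq0$. Since $\abs{br_{-M}}\leq\abs b^{1/2}$, we get inductively from \eqref{eq:shadow} that $r_{-j}-r'_{-j}=O(\abs b^{M-j-1/2})$. Thus $r_0=h'_\omega(x_0)+O(\delta)$, and therefore
$$u_{M'}/u_0=(X\circ G_\omega)'(x_0)+O(\delta).$$
As $\abs{x_0-z_\omega}>\abs b^L$, we obtain $\abs{u_{M'}}\gtrsim\abs b^L\abs{u_0}$. This gives the required bound, because $M'\geq 8L$. If the vector were not horizontal at time $M'$, it would not be horizontal at any of the times $1,\ldots,M'$. We would then have $\abs{u_{M'}}\leq\abs b^{M'/2}\abs{u_0}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $K'$ be the complement in $K$ of the $N$ basins. It is compact and invariant, contains $J$, and is disjoint from $\cC$. For $x\in K'$, Lemma~\ref{lem:cone} applies to one of $x,f(x),\ldots,f^M(x)$. Hence there is $C>0$, depending on $f$, such that on $K'$
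$$\norm{Df^n}\geq C\abs b^{n/4},\qquad\text{so that}\qquad\norm{Df^n}^2/\abs{\det Df^n}\geq C^2\abs b^{-n/2}.$$
This uniform exponential gap between singular values implies that $K'$ has a dominated splitting \cite{bg}.

Let $x\in W^u(q)$ have an orbit disjoint from $\cC$. The tangent vectors to $W^u_{\rm loc}(q)$ are horizontal, so Lemma~\ref{lem:cone} applies to the tangent vector to $W^u(q)$ at a remote preimage of $x$. We use this twice.

Suppose first that there is a semi-parabolic cycle, or another attracting cycle. It lies in $K'$, so its multipliers have distinct moduli, and its basin is disjoint from $\cC$. By Theorem~\ref{thm:crit}, some tangent vector to $W^u(q)$ in this basin is tangent to the strong stable foliation. It decays at the rate of the smaller multiplier, which is less than $\abs b^{1/2}$ per iterate. This contradicts Lemma~\ref{lem:cone}. So there is no such cycle, and $f$ is hyperbolic by Theorem~\ref{thm:lp}.

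Suppose now that no point of $\cC$ escapes. Let $x\in W^u(q)\setminus K^+$, and let $(u_n)$ be tangent to $W^u(q)$ along its orbit. For large $n$ this vector is horizontal, so
$$\frac{u_{n+1}}{x_{n+1}}=\frac{2u_n}{x_n}\big(1+O(1/\abs{x_n})\big)\neq0,$$
and $2^{-n}u_n/x_n$ has a non-zero limit. This means that $G^+|_{W^u(q)}$ has no critical point outside $K^+$. If $J$ were disconnected, take $\Delta$ as in Theorem~\ref{thm:bs} and $0<r<\min_{\partial\Delta}G^+$. By compactness, some component $O$ of $\Delta\cap\set{G^+<r}$ has a disconnected intersection with $K^+$. But the gradient flow retracts $O$ onto $O\cap\set{G^+\leq r'}$ for all $0<r'<r$. So $O\cap K^+$ is a decreasing intersection of continua, a contradiction.
\end{proof}

\section{Configurations}\label{sec:config}

This section is purely one-dimensional. We describe the limit as $b\to0$ of the maps that we want to construct.

\subsection{The combinatorial model}\label{subs:model}
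Let $e_i=2^i-1$, so that $e_{i+1}=2e_i+1$. Fix $i_0\in\set{1,2}$ with $i_0\leq\nu$, and hyperbolic components $H_{i_0},\ldots,H_\nu$ of $\cM$. The value $i_0=1$ corresponds to connected Julia sets, and $i_0=2$ to disconnected ones.

A \emph{configuration} is a family $(\gamma_i,m_i)\in H_i\times\C^*$, $i_0\leq i\leq\nu$. We put $E_i=-w_{e_i}/m_i$. The meaning of these numbers is as follows. The $i$-th window will have scale $E_ib^{e_i}$. In the rescaled coordinate the return map will be $Q_{\gamma_i}$, and $v_*$ will sit at $\gamma_i+m_i$.

Consider the following rule on pairs $(j,u)$, where $1\leq j\leq e_\nu$ and $u\in\C^*$:
\begin{equation}\label{eq:rule}
(j,u)\longmapsto(2j-e_i,\ u^2/E_i)\qquad\text{if }e_{i-1}<j<e_i .
\end{equation}
We have $1=2(e_{i-1}+1)-e_i\leq 2j-e_i<j$. So every orbit stops, at a pair whose first entry is some $e_i$, $i\geq1$. If $j$ is not itself of this form, the orbit of $(j,w_j)$ stops at a pair
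\begin{equation}\label{eq:landing}
(e_i,\,-w_{e_i}P(m)),
\end{equation}
where $P$ is a non-constant monomial in $m_{i+1},\ldots,m_\nu$, whose coefficient depends only on the $w_k$. We let $\cP_i$ be the finite set of monomials arising in this way for a given $i\geq1$. Note that $\cP_\nu$ is empty.

\emph{Distinct elements of $\cP_i$ have distinct exponents.} Indeed, if the rule is applied successively with indices $i_1,\ldots,i_r$, then the exponent of $m_k$ is $\sum_{h:\,i_h=k}2^{r-h}$. These binary expansions determine $r$ and the $i_h$, and we recover $j$ by going backwards from $e_i$.

\begin{defi}
A configuration is \emph{admissible} if no $\gamma_i$ is superattracting, $\gamma_\nu+m_\nu\in U_{\gamma_\nu}$, and for $i_0\leq i<\nu$:
\begin{enumerate}[({A}1)]
\item $\gamma_i+m_i\in J_{\gamma_i}$, and the holomorphic motion of this point over $H_i$ is not the map $\gamma\mapsto\gamma+m_i$;
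\item $\gamma_i+m_i+m_iP(m)\in U_{\gamma_i}$ for every $P\in\cP_i$;
\item $\lambda(\gamma_i)^2$ generates a dense subgroup of the torus $\C^*/\mu_0^\Z$.
\end{enumerate}
\end{defi}

\subsection{Existence}

\begin{prop}\label{prop:config}
For any choice of the $H_i$ there exists an admissible configuration. We can require in addition that finitely many given non-constant monomials in the $m_i$ take non-real values.
\end{prop}

The difficulty is that in (A2) we have no control on the arguments of the $P(m)$. It is overcome by the next lemma.

\begin{lem}\label{lem:spiral}
Let $\gamma\in\cM$ be hyperbolic, with $\arg\lambda(\gamma)\notin\pi\mathbb Q$. There exists $\vartheta\in(0,1)$ such that for all $Z\in J_\gamma$, $0<r\leq1$ and $\xi\in\C^*$, there is $Z'\in J_\gamma\cap D(Z,r/2)$ such that
$$\set{Z'+\zeta,\ \ 0<\abs\zeta\leq\vartheta r,\ \abs{\arg(\zeta/\xi)}\leq\pi/4}\subset U_\gamma .$$
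\end{lem}

\begin{proof}
By expansion and bounded distortion there are $r_0,\vartheta_0>0$ such that $D(Z,r/2)$ always contains the image of $D(\beta(\gamma),r_0)$ under a univalent inverse branch $h$ of some iterate of $Q_\gamma$, with $\abs{h'(\beta(\gamma))}\geq\vartheta_0r$.

Take a round disk in $U_\gamma$ whose boundary touches $J_\gamma$, and pull it back near $\beta(\gamma)$. We get a truncated cone of half-angle $\pi/3$ contained in $U_\gamma$, with vertex in $J_\gamma$. Now iterate the inverse branch fixing $\beta(\gamma)$. By the assumption on $\arg\lambda(\gamma)$, we obtain finitely many truncated cones of half-angle $0.3\pi$ in $U_\gamma$, with vertices in $J_\gamma$, whose axes are $0.01\pi$-dense among all directions. We can take them so close to $\beta(\gamma)$ that, by the Koebe Distortion Theorem, every $h$ as above is almost affine on them. The image under $h$ of a suitable one contains the required cone.
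\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:config}]
Each $H_i$ has a Cremer parameter on its boundary, at which the critical value belongs to the Julia set. By lower semi-continuity of Julia sets, $H_i$ contains parameters $\gamma$ satisfying the hypothesis of Lemma~\ref{lem:spiral} for which $\operatorname{dist}(\gamma,J_\gamma)$ is arbitrarily small.

\emph{Step 1: the moduli.} For $i=i_0,\ldots,\nu-1$, in this order, choose such a parameter $\gamma_i$, with constant $\vartheta_i$, and a point $Y_i\in J_{\gamma_i}$ such that $\rho_i=\abs{Y_i-\gamma_i}$ is very small in terms of all the previous choices. Then choose any $\gamma_\nu$ and a very small $\rho_\nu$.

Assume that $\rho_k/2\leq\abs{m_k}\leq2\rho_k$ for all $k$. The quotient of two distinct elements of $\cP_i\cup\set1$ is a non-constant Laurent monomial in $m_{i+1},\ldots,m_\nu$. It is very small or very large, according to the sign of the exponent of the last variable which occurs in it. So we can arrange that the elements of $\cP_i$, $i_0\leq i<\nu$, are ordered as $P_1,P_2,\ldots$ with
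$$\abs{P_k(m)}\leq\frac{\vartheta_i}{100}\abs{P_{k-1}(m)},\qquad P_0=1 .$$

\emph{Step 2: the exact values.} Let $m_\nu=\rho_\nu$, so that $\gamma_\nu+m_\nu\in U_{\gamma_\nu}$. Assume that $m_\nu,\ldots,m_{i+1}$ have been chosen, and put $\xi_k=(Y_i-\gamma_i)P_k(m)$ and $r_k=\abs{\xi_k}/10$. Starting from $Z_0=Y_i$, apply Lemma~\ref{lem:spiral} to $(Z_{k-1},r_{k-1},\xi_k)$ to get a point $Z_k\in J_{\gamma_i}$. Since $\abs{\xi_k}\leq\vartheta_ir_{k-1}/10$, the disks $D(Z_k,r_k)$ are nested and
$$D(Z_k+\xi_k,\abs{\xi_k}/2)\subset U_{\gamma_i}\qquad(k\geq1).$$
Choose an iterated preimage $Z$ of $\beta(\gamma_i)$ in the last of the disks $D(Z_k,r_k)$, and put $m_i=Z-\gamma_i$. Then $\abs{Z-Y_i}\leq\rho_i/10$, so $Z+m_iP_k(m)$ is within $\abs{\xi_k}/5$ of $Z_k+\xi_k$. This gives (A2). Condition (A1) holds as well. Indeed the polynomials $\gamma\mapsto Q_\gamma^n(\gamma+m_i)$ have distinct degrees, so $\gamma+m_i$ is not persistently preperiodic.

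\emph{Step 3: perturbation.} For $i<\nu$ move $\gamma_i$ slightly, let $Z$ follow, and keep $m_i=Z-\gamma_i$. Move $(\gamma_\nu,m_\nu)$ freely. This preserves (A1) and the open condition (A2). Both $m_i$ and $\lambda(\gamma_i)$ are non-constant holomorphic functions of $\gamma_i$, so all the remaining requirements hold for a generic perturbation.
\end{proof}

For Theorem~\ref{thm:all_b} we need to prescribe the argument of $m_1$. \emph{Whenever $c_0=-2$, we take for $\omega^*$ the past with positive entries.} Then all the $w_j$ are positive.

\begin{prop}\label{prop:config_ray}
Let $c_0=-2$, $i_0=1$ and $\nu\geq2$. For every $\varphi\in\R$ there exist hyperbolic components $H_i$ and an admissible configuration with $\arg m_1=\varphi$.
\end{prop}

\begin{proof}
Let $H_1$ be the main cardioid, and let $\gamma_1\in H_1\setminus\set0$ satisfy (A3). Let $\gamma_1+m_1$ be the first point of $J_{\gamma_1}$ on the ray from $\gamma_1$ with argument $\varphi$. For $1<i<\nu$, take a real hyperbolic $\gamma_i\in\cM$ close to $-2$, and let $\gamma_i+m_i$ be the first real point of $J_{\gamma_i}$ to the left of $\gamma_i$. Since $-\beta(\gamma_i)$ is close to $\gamma_i$, the number $m_i<0$ is as small as we wish. Take any hyperbolic $\gamma_\nu\in\cM$ and a small $m_\nu<0$.

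Then $E_i>0$ for $i\geq2$, so $P(m)\in(-1,0)$ for all $P\in\bigcup\cP_i$, and (A2) holds. For $1<i<\nu$ replace $\gamma_i+m_i$ by a nearby preimage of $\beta(\gamma_i)$, and perturb the levels $i\geq2$ as in Step~3 above.

It remains to check (A1) for $i=1$. Suppose that $\gamma+m_1\in J_\gamma$ for all $\gamma\in H_1$. Then $\abs{m_1}=1$, and the derivatives $d_n$ of $Q_\gamma^n(\gamma+m_1)$ at $\gamma=0$ are bounded by the Cauchy estimates. Since $\abs{d_{n+1}}\geq2\abs{d_n}-1$, this forces $\abs{d_1}=\abs{2m_1+1}\leq1$, so $m_1=-1$. But $\gamma-1$ escapes under $Q_\gamma$ for $\gamma=-1/2$.
\end{proof}

\section{Construction of the return maps}\label{sec:folds}

\emph{In this section we fix an admissible configuration, and $b$ tends to $0$ along a sequence.}

\subsection{Folds and their pull-backs}

\begin{defi}
A \emph{fold} with center $a$, scale $\e\in\C^*$, value $v$ and radius $\eta$ is a map
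$$R(t)=v+\phi\big((t-a)/\sqrt\e\big)^2,\qquad\abs{t-a}<\eta\abs\e^{1/2},$$
where $\phi$ is univalent on $\dd_\eta$, $\phi(0)=0$ and $\phi'(0)=1$.
\end{defi}

Radii will always be independent of $b$. By the Koebe Distortion Theorem, on the disk $\abs{t-a}\leq\eta\abs\e^{1/2}/2$ we have
\begin{equation}\label{eq:fold}
R(t)=v+\frac{(t-a)^2}{\e}\Big(1+O\Big(\frac{\abs{t-a}}{\abs\e^{1/2}}\Big)\Big),\qquad
R'(t)=\frac{2(t-a)}{\e}\Big(1+O\Big(\frac{\abs{t-a}}{\abs\e^{1/2}}\Big)\Big).
\end{equation}

Given a past $\omega$, fix $r$ such that $\theta^0=t_\omega/\mu_0^r$ satisfies $\abs{\theta^0}<t_0/4$. Near $\theta^0$ the map
$$g_\omega(t)=G_\omega(X(\mu^rt))$$
is a fold with value $v_\omega$, which we call a \emph{basic fold}. Its center $\theta$ tends to $\theta^0\neq0$, and its scale tends to some $\e^0\neq0$. We take its domain small compared with $\abs{\theta^0}$. By Lemma~\ref{lem:gap} it is realized by $f^{r+M'}$ with error $O(\delta)$. If $c_0=-2$, then $t_\omega=(\pi k/2)^2$ for a positive odd integer $k$, and $g_\omega(t)\to4^{M'}(2^r\sqrt t-\pi k/2)^2$. In this case
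\begin{equation}\label{eq:chebyshev}
\theta^0>0\quad\text{and}\quad\e^0=\pi^2k^2\,4^{-M'}16^{-r}>0 .
\end{equation}

New folds are obtained from old ones by pulling back.

\begin{lem}\label{lem:pullback}
Let $R$ be a fold on a disk $\Delta$, with data $(a,\e,v,\eta)$. Let $h_0=\mathrm{id},h_1,\ldots,h_n$ be univalent maps on $\Delta$, and $F_k=h_{k-1}\circ h_k^{-1}$. Assume that $R$ and the $F_k$ are realized with error $\delta'$, and that $\abs{\e h_k'(a)^2}^{1/2}\geq\rho$ for all $k$, where $n\delta'=o(\rho)$. Then $R\circ h_n^{-1}$ restricts to a fold with data $(h_n(a),\e h_n'(a)^2,v,\eta/16)$, which is realized with error $O(n\delta'/\rho)$.
\end{lem}

\begin{proof}
By the Koebe Theorem the domain of the new fold lies in $h_n(\frac14\Delta)$. Follow an orbit along $F_n,\ldots,F_1$, and read its $t$-coordinate at each stage through $h_k^{-1}$. As long as the resulting point is in $\frac12\Delta$, each step moves it by $O(\delta'\abs\e^{1/2}/\rho)$. So it remains in $\frac12\Delta$, where $R'=O(\abs\e^{-1/2})$.
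\end{proof}

\subsection{Towers}
Put $\delta_i=\abs b^{M-2^{i+1}}$. Note that $\delta_i=o(\abs b^{e_\nu})$ for all $i\leq\nu$.

\begin{defi}
A \emph{tower of height $i$} consists, for each $b$ in the sequence, of a domain $\Omega$ of parameters $c$ and of folds $R_k$, $i_0\leq k\leq i$, depending holomorphically on $c\in\Omega$. The fold $R_k$ has center $a_k$, scale $\e_k$ and value $v_k$, and is realized by an iterate $f^{T_k}$ with error $\delta_k$. Letting $\Gamma_k=(v_k-a_k)/\e_k$, we require that, uniformly on $\Omega$:
\begin{enumerate}[({T}1)]
\item $v_*=O(\abs b^{e_{i_0}/2})$, \ $v_k=v_*+(w_{e_k}+o(1))b^{e_k}$ \ and \ $\e_k=(E_k+o(1))b^{e_k}$;
\item $\Gamma_k\to\gamma_k$ and $T_{k+1}/T_k\to\infty$ for $k<i$;
\item $\Gamma_i$ is a biholomorphism from $\Omega$ onto $\dd_3$.
\end{enumerate}
We call $Z=(t-a_k)/\e_k$ the coordinate of the $k$-th \emph{window}.
\end{defi}

Condition (T3) will come from the following remark, which is clear after rescaling.
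\begin{itemize}
\item[$(*)$] Let $A_b\to A$ and $B_b\to B$ be holomorphic functions near a simple zero $y$ of $A$, with $B(y)\neq0$, and let $\rho_b\to0$ in $\C^*$. Then $A_b/(\rho_bB_b)$ maps a domain, which shrinks to $y$, biholomorphically onto $\dd_3$.
\end{itemize}

\begin{lem}\label{lem:first}
Consider a basic fold whose past has depth $e_{i_0}$. Assume that there are integers $s=s(b)$ such that $\e^0\mu_0^{-2s}/b^{e_{i_0}}\to E_{i_0}$. Then there is a tower of height $i_0$.
\end{lem}

\begin{proof}
Pull back the basic fold $s$ times by the linear map. By Lemma~\ref{lem:pullback} we get a fold with center $a_{i_0}=\theta\mu^{-s}=O(\abs b^{e_{i_0}/2})$ and with the required scale. The error is $O(s\delta\abs b^{-e_{i_0}/2})$, which is less than $\delta_{i_0}$. The value is given by Lemma~\ref{lem:values}. By \eqref{eq:transverse}, as a function of $y=(c-c_0)/\abs b^{1/3}$, the quantity $(v_{i_0}-a_{i_0})/\abs b^{1/3}$ converges to a non-zero multiple of $y$. So $(*)$ provides $\Omega$. On this domain $v_*=a_{i_0}+O(b^{e_{i_0}})$, which completes (T1).
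\end{proof}

\subsection{The inductive step}

\begin{prop}\label{prop:step}
If there is a tower of height $i<\nu$, then along a subsequence there is a tower of height $i+1$.
\end{prop}

\begin{proof}
We use $\gamma=\Gamma_i\in\dd_3$ as the parameter. Let $g$ be a basic fold whose past has depth $e_{i+1}$, and let $v_{i+1}$ be its value. By (T1) and Lemma~\ref{lem:values}, $v_{i+1}=O(\abs b^{1/2})$, and its coordinate in the $i$-th window is
\begin{equation}\label{eq:marked}
\frac{v_{i+1}-a_i}{\e_i}=\gamma-\frac{w_{e_i}}{E_i}+o(1)=\gamma+m_i+o(1).
\end{equation}
We will pull back $g$ until its center is at this point, and adjust its scale on the way.

\emph{Step 1: gaining a factor of about $b$.} Take a fold with center $\theta^0+o(1)$ and scale $\e$. Let $s_1$ be such that $\abs b^{1/2}\ll\abs{\mu_0}^{-s_1}\ll1$. After $s_1$ linear pull-backs the center is $(\theta^0+o(1))\mu_0^{-s_1}$, and the whole domain is much farther from $0$ than $v_{i+1}$ is. So we can pull back univalently by $g$. By \eqref{eq:fold}, $(g')^2=(4+o(1))(g-v_{i+1})/\e^0$ at the new center. Hence the new fold again has center $\theta^0+o(1)$, and its scale is
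$$\e\,\mu_0^{-s_1}\,\frac{\e^0}{4\theta^0}\,(1+o(1)).$$

Let $s$ be an integer such that $\abs{\mu_0}^{-s}=\abs b^{1+o(1)}$, to be chosen below. Split it into three almost equal parts, and perform the above operation three times, starting from $g$. Then pull back linearly until the center is $\tau(1+o(1))$, where $\tau\in\theta^0\mu_0^\Z$ depends only on $b$ and $\abs\tau\asymp\abs b^{1/4}$. The scale is now
\begin{equation}\label{eq:scale1}
C\tau^2\mu_0^{-s}(1+o(1)),
\end{equation}
for some constant $C\neq0$.

\emph{Step 2: entering the window.} In the coordinate of the $i$-th window, the center is $Z_0=(\tau/\e_i)(1+o(1))$, which is large. By \eqref{eq:fold}, for $\abs Z\leq2\abs{Z_0}^{1/2}$ the map $R_i$ reads
$$S(Z)=\gamma+Z^2(1+O(\abs b^{1/8})),\qquad S'(Z)=2Z(1+O(\abs b^{1/8})).$$
Take successive preimages $Z_k$ of $Z_0$, holomorphic in $\gamma$. As long as $Z_0,\ldots,Z_{k-1}$ have modulus at least $10$, $\log\abs{Z_k}$ differs from $2^{-k}\log\abs{Z_0}$ by less than $1/2$. Stop at an integer $n$, independent of $\gamma$, such that $3\leq2^{-n}\log\abs{Z_0}\leq7$. Then $2^n\asymp\abs{\log\abs b}$ and $10\leq\abs{Z_n}\leq e^8$. Since $Z_{k+1}^2=(Z_k-\gamma)(1+O(\abs b^{1/8}))$, we have
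$$(S^n)'(Z_n)=2^n\,\frac{Z_0}{Z_n}\prod_{k<n}\Big(1-\frac\gamma{Z_k}\Big)(1+o(1)),$$
and the product is bounded away from $0$ and $\infty$. By \eqref{eq:scale1}, after these $n$ pull-backs the scale is $\e_i^2\,4^{-n}\mu_0^{-s}$ times a holomorphic function of $\gamma$ which is bounded away from $0$ and $\infty$.

The integer $n$ does not depend on $s$. We now take $s=s_0+s'$, where $4^{-n}\abs{\mu_0}^{-s_0}\asymp\abs b$ and $s'\in\Z$ is fixed. Recall that $e_{i+1}=2e_i+1$. By Montel's theorem, along a subsequence $Z_n$ converges to a holomorphic function $W(\gamma)$ with $\abs W\geq10$, and the scale is
$$\big(\Psi(\gamma)\mu_0^{-s'}+o(1)\big)\,b^{e_{i+1}},$$
where $\Psi$ does not vanish. Changing $s'$ only multiplies $Z_0$ by $1+o(1)$, so we can use the same subsequence and the same $W$ and $\Psi$ for all $s'$.

\emph{Step 3: reaching the critical value.} Let $Y(\gamma)$, $\gamma\in H_i$, be an iterated preimage of $\beta(\gamma)$ such that $Y(\gamma_i)$ is close to $\gamma_i+m_i$. By (A1), the continuity of the holomorphic motion and Hurwitz's theorem, the function $\gamma+m_i-Y(\gamma)$ has an isolated zero $\gamma'$, which can be made arbitrarily close to $\gamma_i$.

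We work near $\gamma'$. The point $W(\gamma)$ escapes under $Q_\gamma$, so it has an iterated preimage close to $\beta(\gamma)$. Pull this preimage back $l$ times by the branch of $Q_\gamma^{-1}$ fixing $\beta(\gamma)$, and then by the inverse branch sending $\beta(\gamma)$ to $Y(\gamma)$. All these branches are locally univalent, because the critical orbit is contained in $U_\gamma$. We obtain an escaping point $Y_l(\gamma)$ which converges exponentially fast to $Y(\gamma)$ as $l\to\infty$. By linearization at $\beta(\gamma)$, the derivative at $W(\gamma)$ of the whole inverse branch is $\lambda(\gamma)^{-l}\Theta_l(\gamma)$, where $\Theta_l$ converges to a non-vanishing function $\Theta$.

For large $l$, the function $\gamma+m_i-Y_l(\gamma)$ has a zero $\gamma^{(l)}$ exponentially close to $\gamma'$. This zero is simple. Indeed the graph of $Y_l$ is close to that of $Y$ and disjoint from it, and such a graph is transverse near $\gamma'$ to the graph of $\gamma+m_i$, by \cite[Lem. 6.4]{bls}.

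Fix $l$ and $s'$. Since $S\to Q_\gamma$, we can perform these finitely many pull-backs with $S$ in place of $Q_\gamma$. We get a fold $R_{i+1}$ with value $v_{i+1}$, whose center converges to $Y_l(\gamma)$ in the coordinate of the window. By \eqref{eq:marked} and $(*)$, there is a domain shrinking to $\gamma^{(l)}$ on which (T3) holds at height $i+1$. On this domain
\begin{equation}\label{eq:scale3}
\Gamma_i\to\gamma^{(l)}\quad\text{and}\quad\frac{\e_{i+1}}{b^{e_{i+1}}}\to\big(\Psi\,\Theta_l^2\,\lambda^{-2l}\big)(\gamma^{(l)})\,\mu_0^{-s'} .
\end{equation}

We apply Lemma~\ref{lem:pullback} once, to the whole chain of pull-backs. In Steps 2 and 3 the successive domains are small compared with their distance to the critical value of $R_i$, so the chain is univalent on the domain of $g$. It has length $O(\abs{\log\abs b})$, and all the intermediate scales are $\gtrsim\abs b^{e_{i+1}}$. The error is therefore
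$$O\big(\abs{\log\abs b}\,\delta_i\abs b^{-e_{i+1}/2}\big)=o(\delta_{i+1}).$$
The radius of $R_{i+1}$ depends only on $g$. Moreover $T_{i+1}\geq nT_i$, with $n\to\infty$.

\emph{Step 4: adjusting the scale.} Let $l\to\infty$. In the torus $\C^*/\mu_0^\Z$, the second limit in \eqref{eq:scale3} accumulates on a full coset of the closed subgroup generated by $\lambda(\gamma')^2$. By (A3), this coset is as dense as we wish when $\gamma'$ is close enough to $\gamma_i$. So for every $k\geq1$ we can choose $Y$, $l$ and $s'$ such that the two limits in \eqref{eq:scale3} are within $1/k$ of $\gamma_i$ and $E_{i+1}$. Letting $k$ tend to infinity slowly enough as $b\to0$, we get a tower of height $i+1$.
\end{proof}

\section{Hyperbolicity and connected examples}\label{sec:connected}

\emph{In \S\ref{subs:renorm} and \S\ref{subs:fate} we consider a tower of height $\nu$, and we choose $c$ such that $\Gamma_\nu=\gamma_\nu$.} Thus $\Gamma_i\to\gamma_i$ for every $i$.

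\subsection{The renormalized maps}\label{subs:renorm}
Let $\bb_i\subset\cN$ be the bidisk defined by $\abs Z<3$ in the coordinate of the $i$-th window, and let $F_i=f^{T_i}$. In the coordinates $(Z,\sigma/\delta)$, the map $F_i$ converges uniformly on $\bb_i$ to $(Q_{\gamma_i}(Z),0)$. Let $K_i$ be its maximal invariant set in $\bb_i$.

We are in the classical perturbative situation of \cite{HOV2, fs} (see also \cite{is}). The attracting cycle of $Q_{\gamma_i}$ continues to an attracting cycle $A_i$ of $F_i$. For any compact set $Y\subset U_{\gamma_i}$ and small $b$, it attracts all points of $\bb_i$ with $Z\in Y$. Let $\Lambda_i$ be the complement of its basin in $K_i$. It consists of the points whose full $F_i$-orbit stays near $J_{\gamma_i}\times\set0$. By the structural stability of inverse limits of hyperbolic sets, $\Lambda_i$ is a saddle set, on which $F_i$ is conjugate to the natural extension of $Q_{\gamma_i}|_{J_{\gamma_i}}$. In particular it is connected. Saddle points are dense in it, so $\Lambda_i=K_i\cap J$. Hence $\Lambda_i$ is a copy of every polynomial in $H_i$.

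\begin{lem}\label{lem:distinct}
The $f$-orbits of the $A_i$ are pairwise disjoint, and so are those of the $\Lambda_i$.
\end{lem}

\begin{proof}
Since $\gamma_i$ is not superattracting, the top Lyapunov exponent of $F_i$ on $A_i$ converges to a finite negative number. So that of $f$ is $\asymp-1/T_i$. Likewise, every $f$-invariant probability measure on the orbit of $\Lambda_i$ has top exponent $\asymp1/T_i$. Two compact invariant sets which intersect carry a common invariant measure, and $T_{i+1}/T_i\to\infty$.
\end{proof}

\subsection{The orbit of the critical set}\label{subs:fate}
We say that a subset of $\cN$ has \emph{type} $(j,u)$ if $t=v_*+(u+o(1))b^j$ uniformly on it.

\begin{prop}\label{prop:fate}
Let $\omega$ be a past. If $i_0=1$, then $\cC_\omega$ is attracted by the orbit of one of the $A_i$. If $i_0=2$, either the same holds, or some iterate of $\cC_\omega$ has type $(1,u)$, where $u=w_1$ or $u=-w_1P(m)$ for some $P\in\cP_1$.
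\end{prop}

\begin{proof}
By (T1), the coordinate of $v_*$ in the $i$-th window tends to $\gamma_i+m_i$. If $\omega=\omega^*$, or if the depth of $\omega$ exceeds $e_\nu$, then by \eqref{eq:image} and Lemma~\ref{lem:values} we have $t=v_*+o(b^{e_\nu})$ on $f^{M'}(\cC_\omega)$. Since $\gamma_\nu+m_\nu\in U_{\gamma_\nu}$, this set is attracted by $A_\nu$.

Otherwise $f^{M'}(\cC_\omega)$ has type $(j,w_j)$, where $j\leq e_\nu$ is the depth of $\omega$. We claim that types evolve according to the rule \eqref{eq:rule}. Indeed, consider a set of type $(j,u)$ with $e_{i-1}<j<e_i$. On this set $t-a_i=(u+o(1))b^j$, which is $o(\abs{\e_i}^{1/2})$ because $2j\geq e_i+1$. So $R_i$ is defined there, and by \eqref{eq:fold}
$$R_i(t)=v_i+(u^2/E_i+o(1))\,b^{2j-e_i}.$$
As $2j-e_i<e_i$, both $v_i-v_*$ and the error $\delta_i$ are negligible. Hence the image of our set under $F_i$ has type $(2j-e_i,u^2/E_i)$.

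Thus some iterate of $\cC_\omega$ has type $(e_i,u)$, where $u=w_{e_i}$ or $u$ is given by \eqref{eq:landing}. If $i<i_0$ we are done. If $i\geq i_0$, its coordinate in the $i$-th window tends to $\gamma_i+m_i+u/E_i$. This is $\gamma_i$ in the first case, and $\gamma_i+m_i+m_iP(m)$ in the second. By (A2) both points belong to $U_{\gamma_i}$.
\end{proof}

\subsection{Connected Julia sets}

\begin{proof}[Proof of the Main Theorem, type (1)]
Let $c_0$ be any parameter as in \S\ref{subs:limit}. Take $i_0=1$, $\nu=N$, and let $H_i$ be the hyperbolic component of $p_i$. Choose an admissible configuration by Proposition~\ref{prop:config}, and a basic fold whose past has depth $1$. Lemma~\ref{lem:first} applies to the sequence $b=\e^0\mu_0^{-2s}/E_1$, $s\to\infty$. Along a subsequence, Proposition~\ref{prop:step} yields a tower of height $N$. By \S\ref{subs:renorm} we get $N$ distinct attracting cycles, and the copies $\Lambda_i$. By Proposition~\ref{prop:fate} these cycles attract the whole critical set, and we conclude by Theorem~\ref{thm:criterion}. The parameters converge to $(0,c_0)$, and the possible values of $c_0$ are dense in $\partial\cM$.
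\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all_b}]
It is enough to show that every sequence $b\to0$ has a subsequence along which a suitable $c$ exists. We may assume that $b$ converges in $\C^*/16^\Z$. Take $c_0=-2$, $i_0=1$ and $\nu=N$. By Proposition~\ref{prop:config_ray} there is an admissible configuration such that $\arg(E_1b)\to0$.

Fix a past $\omega$ of depth $1$. In \eqref{eq:chebyshev} the integer $k$ can be chosen freely in an arithmetic progression modulo $2^{M+2}$. The corresponding numbers $\e^0$ are dense in $\R_{>0}/16^\Z$. So for any given precision we can fix $k$, and choose $s=s(b)$, so that $\e^016^{-s}/b$ converges to a limit which is that close to $E_1$.

The radius of the basic fold can be taken independent of $k$. Indeed all inverse branches of $X_0$ are univalent on $\dd_2$, and the limit of $G_\omega$ does not depend on $k$. So we can let $k$ tend to infinity slowly in the proof of Lemma~\ref{lem:first}, and we get a tower of height $1$. We conclude as in the previous proof.
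\end{proof}

\section{Disconnected examples}\label{sec:disconnected}

\emph{In this section $c_0=-2$, $i_0=2$, $\nu=N+1$, and $H_2,\ldots,H_\nu$ are the hyperbolic components of $p_1,\ldots,p_N$.}

\subsection{Hyperbolicity}
By Proposition~\ref{prop:config} there is an admissible configuration such that $m_2$ and the numbers $m_2P(m)^3$, $P\in\cP_1$, are not real. Choose a basic fold whose past has depth $e_2=3$, and let $b_0$ be a cube root of $\e^0/E_2$. Then $b_0^3$ is a real multiple of $m_2$, so
\begin{equation}\label{eq:nonreal}
w_1b_0\notin\R\quad\text{and}\quad w_1P(m)b_0\notin\R\ \text{ for }P\in\cP_1 .
\end{equation}
Lemma~\ref{lem:first} applies to the sequence $b=b_016^{-n}$, with $s=3n$. Along a subsequence we get a tower of height $\nu$, and we choose $c$ as in Section~\ref{sec:connected}. Note that now $v_*=O(\abs b^{3/2})$.

\begin{lem}\label{lem:escape}
Let $\Sigma$ be a closed sector with vertex $0$, disjoint from $(0,\infty)$. Then every point of $\cN$ with $t\in\Sigma$ and $\abs t\geq\abs b^2$ escapes.
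\end{lem}

\begin{proof}
Iterate until $\abs t\geq t_0/10$. This takes $s=O(\abs{\log\abs b})$ steps of the linear map, and multiplies $t$ by $4^s(1+o(1))$. Since $X_0^{-1}([-2,2])=[0,\infty)$, the first coordinate of the resulting point lies in a fixed compact subset of $\C\setminus[-2,2]$. Such points escape when $b$ is small.
\end{proof}

By \eqref{eq:nonreal}, the sets of type $(1,u)$ in Proposition~\ref{prop:fate} escape. So by Theorem~\ref{thm:criterion} and Lemma~\ref{lem:distinct}, $f$ is hyperbolic with exactly $N$ attracting cycles. It remains to describe the components of $J$.

\subsection{Isolating the small Julia sets}
For $r<t_0$ let $\cN_r=\cN\cap\set{\abs t<r}$.

\begin{lem}\label{lem:circle}
There are radii $r=r(b)$, converging to an arbitrarily small positive limit, such that all points of $\cN$ with $\abs t=r$ escape. In particular $K\cap\cN_r$ is open and closed in $K$.
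\end{lem}

\begin{proof}
Let $g$ be a basic fold whose past has depth $1$, with $\theta^0$ as small as we wish, and put $r=\abs\theta$. The value of $g$ is $v=(w_1+o(1))b$. By \eqref{eq:fold} and \eqref{eq:chebyshev}, for small real $\varphi$,
$$g(\theta e^{i\varphi})=v-C\varphi^2(1+O(\varphi)+o(1)),\qquad C=(\theta^0)^2/\e^0>0 .$$
Since $w_1b_0$ is not real, there is $\varphi_0>0$ such that for $\abs\varphi\leq\varphi_0$ this number has modulus $\gtrsim\abs b$ and lies in a fixed closed sector disjoint from $(0,\infty)$. So Lemma~\ref{lem:escape} applies to the images of the corresponding points of $\cN$. It applies directly to the rest of the circle. The last assertion follows from Lemma~\ref{lem:gap}.
\end{proof}

By \eqref{eq:fold} we can fix $\eta>0$ such that for every $i$, on the disk $D_i=\set{\abs{t-a_i}\leq\eta\abs{\e_i}^{1/2}}$, we have $\abs{R_i(t)-v_i}\geq0.9\abs{t-a_i}^2/\abs{\e_i}$. We take $r$ as in Lemma~\ref{lem:circle}, with $r<\eta^2/2$, and so small that points of $\cN_r$ have no deep time in $[0,M)$.

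\begin{prop}\label{prop:isolated}
Any connected subset of $K$ which meets $K_i$ is contained in $K_i$. In particular $\Lambda_i$ is a component of $J$.
\end{prop}

\begin{proof}
Let $Y$ be such a set. For every $n\in\Z$, the set $F_i^n(Y)$ meets $K_i$, so it is contained in $\cN_r$. If it had a point with $t\in\partial D_i$, the image of this point under $F_i$ would satisfy $\abs t\geq0.9\eta^2-o(1)>r$. So by connectedness $t\in D_i$ on $F_i^n(Y)$. In this region $F_i$ at least doubles $\abs Z$ when $\abs Z\geq3$. Hence $F_i^n(Y)\subset\bb_i$ for all $n$.
\end{proof}

The fixed point $q$ does not belong to $\bb_i$, because $\abs{a_i}\asymp\abs b^{3/2}\gg\abs{\e_i}$. So $J$ is disconnected. By \cite{DL}, its quasi-solenoidal components are its non-trivial periodic components, and the $\Lambda_i$ are among them.

\subsection{No other quasi-solenoids}
The next result completes the proof of the Main Theorem.

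\begin{prop}
Every quasi-solenoidal component $\Lambda$ of $J$ is an iterate of one of the $\Lambda_i$.
\end{prop}

\begin{proof}
\emph{Step 1: some iterate of $\Lambda$ meets $\cN_r$.} Suppose not. By Lemma~\ref{lem:gap} there is $\rho>0$, independent of $b$, such that $f^{M'}$ maps $K\cap\set{\abs z<\rho}$ into $\cN_r$. So $\abs{x_n}\geq\rho$ for all $x\in\Lambda$ and $n\in\Z$. The $x_n$ are within $o(1)$ of $[-2,2]$, so by connectedness the sign of $\operatorname{Re}x_n$ does not depend on $x\in\Lambda$.

The set of points of $[-2,2]$ whose orbit under $Q_{-2}$ avoids $\dd_\rho$ is uniformly expanding, and its points are determined by their sequences of signs. Fix $k$ such that $\abs{(Q_{-2}^k)'}\geq3$ on this set. If $x,x'\in\Lambda$, then by compactness $\Delta_n=x_n-x'_n$ is $o(1)$ uniformly in $n$, and
$$\abs{\Delta_{n+k}}\geq(3-o(1))\abs{\Delta_n}-o(1)\abs{\Delta_{n-1}} .$$
Taking the supremum over $n\in\Z$ gives $x=x'$, a contradiction. So we may assume that $\Lambda\subset\cN_r$.

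\emph{Step 2: the semi-local component.} Let $C$ be the component of $K^+\cap\cN_r$ containing $\Lambda$, and let $T>M+1$ be a multiple of the period of $\Lambda$. By Lemmas~\ref{lem:gap} and~\ref{lem:circle}, $f^T(\overline C)$ is disjoint from $\partial\cN_r$, so $f^T(\overline C)\subset C$. Hence $\bigcap_{n\geq0}f^{nT}(C)$ is a connected compact subset of $K$ containing $\Lambda$. If $C$ meets an attracting basin, this subset contains an attracting periodic point, and Proposition~\ref{prop:isolated} shows that $\Lambda$ is an iterate of some $\Lambda_i$. So assume that $C\subset J^+$; we will reach a contradiction.

The forward orbits of points of $C$ avoid $\cC$. By Lemma~\ref{lem:cone}, a tangent vector to $\set{\sigma=\mathrm{const}}$ at a point of $C$ does not decay faster than $\abs b^{n/4}$. On the other hand stable vectors are $O(\abs b^n)$, by hyperbolicity. So the stable lamination is transverse to the disks $\set{\sigma=\mathrm{const}}$ along $C$. Since $K^+$ avoids $\cN\cap\set{\abs t=r}$, it follows that $C$ is a union of disjoint graphs over $\set{\abs\sigma<\delta}$, each of them contained in a stable manifold. Let $\Pi$ be the projection along these graphs onto $E=C\cap\set{\sigma=0}$.

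\emph{Step 3: the induced map.} The set $E$ is a compact component of $K^+\cap W^u(q)$. It is not a point, because $\Lambda$ contains non-trivial unstable continua. It is full by the maximum principle, has empty interior by \cite[Lem. 2.1]{DL}, and is locally connected by \cite[Thm 3.6]{DL}. So it is a dendrite.

Since $W^u(q)$ is transverse to the stable lamination along $J$, the map $\pi=\Pi\circ f^T:E\to E$ is locally injective. A locally injective path in a dendrite is injective, so $\pi$ is injective.

Finally $\pi$ is positively expansive. Indeed, assume that $\pi^n(x)$ and $\pi^n(y)$ are very close for all $n\geq0$. Then $f^{nT}(x)$ and $f^{nT}(y)$ lie on very close stable graphs. By uniform transversality and induction on $n$, $f^{nT}(y)$ stays in a small local unstable manifold of $f^{nT}(x)$, so $x=y$. But a compact metric space with an injective positively expansive map is finite \cite{ck}, and this is the desired contradiction.
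\end{proof}

\subsection{Concluding remarks}
In our construction the Jacobian has to tend to $0$ as $N$ grows. The rule \eqref{eq:rule} raises the coefficients $u$ to high powers. For fixed $b$ they eventually compete with the powers of $b$, and the exponents no longer determine the itinerary of the critical set. We do not know whether this is only a limitation of the method.

\begin{question}
Is there a value of $b$ such that the hyperbolic maps in the family $(f_{b,c})_{c\in\C}$ have an unbounded number of attracting cycles? Does this hold for every $b$ with $0<\abs b<1$?
\end{question}

\end{document}
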